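\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\pp}{\mathfrak p}\newcommand{\nn}{\mathfrak n}
\newcommand{\V}{\mathsf V}\newcommand{\LL}{\mathcal L}\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}\newcommand{\Ss}{\mathcal S}\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
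\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\cro}{cr}\DeclareMathOperator{\im}{im}

\begin{document}

\title{Weak separation for Grassmannian cluster variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two Pl\"ucker coordinates lie in a common cluster exactly when their index sets are weakly separated. We extend this description to all cluster variables of all Grassmannians. A cluster variable of degree $r$ for $\Gr(k,n)$ is encoded by a cyclic binary word of length $rn$, which we call a tight necklace. Two variables of degrees $r$ and $r'$ are compatible if and only if their necklaces cross exactly $rr'$ times. We also extend the purity theorem: every maximal weakly separated collection of tight necklaces has $k(n-k)+1$ elements, and each non-frozen element can be flipped in exactly one way. The clusters are the collections obtained by flips from a Pl\"ucker cluster. The proof uses configurations of subspaces, vector bundles on a cycle of projective lines, and Hamiltonian flows.
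\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Pl\"ucker coordinates form the best understood part of Scott's cluster structure on the Grassmannian \cite{Sc}. They are governed by the \emph{weak separation} of Leclerc and Zelevinsky \cite{LZ}. Oh--Postnikov--Speyer \cite{OPS} and Danilov--Karzanov--Koshevoy \cite{DKK} proved that every maximal weakly separated collection of $k$-subsets of $[n]$ has $k(n-k)+1$ elements. By \cite{Sc,OPS}, these collections are the clusters made of Pl\"ucker coordinates.

Much less is known about the remaining cluster variables, of which there are usually infinitely many. For $k=3$, Fomin and Pylyavskyy \cite{FP} conjectured that webs describe both the variables and their compatibility. Fraser \cite{Fr} treated $\Gr(3,9)$ and $\Gr(4,8)$. Li, Wang and Williams \cite{LWW} showed that planar tree webs give cluster variables for $k=4$, as was known for $k=3$ \cite{FP}. For general $k$ one can label cluster variables by modules \cite{JKS} or by tableaux \cite{CDFL}. Compatibility then becomes a question about extensions or tensor products of modules.

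In this paper we show that weak separation itself governs the whole cluster structure. A \emph{necklace of rank $r$} is a set of $r$ sequences in $\{0,1\}^{\Z}$ that form one orbit under the shift by $n$. We write it as a word of length $rn$. The \emph{crossing number} $\cro(w,w')$ is the number of triples $(a,b,i)\in w\times w'\times[n]$ such that
\[
(a_i,b_i)=(0,1),\quad\text{and}\quad (a_j,b_j)=(1,0)\ \text{ at the first $j>i$ with $a_j\ne b_j$.}
\]
Two distinct necklaces of ranks $r,r'$ are \emph{weakly separated} if $\cro(w,w')=rr'$. For two $k$-subsets, viewed as necklaces of rank one, this is the usual notion. A necklace is \emph{tight} if $\cro(w,w)=r^2-1$ and it comes from a stable configuration of subspaces (Definition \ref{def:tight}). The tight necklaces of rank one are the $k$-subsets. Throughout, $2\le k\le n-2$.

\begin{thmA}
There is an injective map $x\mapsto w(x)$ from the cluster and frozen variables of $\Gr(k,n)$ to tight necklaces, with $w(P_I)=I$. The rank of $w(x)$ is the degree of $x$. For distinct variables $x,x'$ of degrees $r,r'$ we have
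\[
\cro(w(x),w(x'))\ge rr',
\]
with equality if and only if $x$ and $x'$ lie in a common cluster.
\end{thmA}

\begin{thmB}
Every maximal weakly separated collection of tight necklaces has $k(n-k)+1$ elements. Each non-frozen element of it can be replaced by exactly one other tight necklace so that the collection stays weakly separated; we call this a \emph{flip}. The map $w$ turns mutations into flips. It identifies the clusters with the collections obtained by flips from a Pl\"ucker cluster.
\end{thmB}

Here clusters include their frozen variables. We do not prove that any two maximal collections are related by flips. By Theorem B, this is equivalent to the statement that every tight necklace comes from a cluster or frozen variable, and we leave that question open.

Several ingredients come from earlier work. We attach to each tight necklace a Schofield determinant; such determinants were used as cluster variables by Fei \cite{Fei}. Hua and Polishchuk \cite{HP} related vector bundles on a cycle of projective lines to positroid varieties, and our bundles extend theirs from vectors to subspaces. The lexicographic braids in Lemma \ref{lem:gallery} are variants of Lorenz braids \cite{BW}. Section \ref{sec:nonzero} uses Frobenius splitting in the manner of \cite{BK,Kn}. Theorem \ref{thm:flow} is modelled on Bongartz completion (compare \cite{CL}), and the Lagrangian disks of \cite{CG} suggested the definition of tightness.

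\section{Background on Grassmannians, configurations, and necklaces}

\subsection{Grassmannians}
Let $R$ be the homogeneous coordinate ring of $\Gr(k,n)$, viewed as the ring of $\SL_k$-invariant polynomials in $v_1,\dots,v_n\in\C^k$. It is a unique factorization domain of dimension $m=k(n-k)+1$, generated by the Pl\"ucker coordinates $P_I$. ``Homogeneous'' always means homogeneous in each $v_i$. The \emph{degree derivations} $\deg_1,\dots,\deg_n$ multiply a homogeneous function by its degrees in $v_1,\dots,v_n$.

\subsection{Configurations and determinants}
A \emph{configuration} $M=(W;U_1,\dots,U_n)$ is a vector space $W$ with $n$ subspaces. We write $r=\dim W$ for its \emph{rank} and $d_i=\dim U_i$, and we assume $\sum d_i=kr$. A morphism is a linear map carrying each $U_i$ into $U_i'$. We call $M$ \emph{semistable} if $\sum_i\dim(U_i\cap W')\le k\dim W'$ for all subspaces $W'\subset W$. It is \emph{stable} if the inequality is strict for $0\ne W'\ne W$.

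A \emph{test space} $\V$ of \emph{level} $q$ is the space $V=\C^{kq}$ with $n$ based subspaces $L_i$ of dimension $q$. After choosing bases in $M$, set
\[
\Delta^\V(M)=\det\Big(\bigoplus_i U_i\otimes L_i\longrightarrow W\otimes V\Big).
\]
A change of bases in $M$ multiplies all determinants of level $q$ by $c^q$, for a single constant $c$. At level one, with $L_i=\C v_i$, we obtain an element $x_M\in R$ of degree $r$ and multidegree $(d_i)$. It is well defined up to a scalar, and we ignore such scalars. Configurations of rank one give the Pl\"ucker coordinates.

We use the following facts \cite{Ki,DW,SV}. Let $\LL=\OO(1,\dots,1)$ on $\prod_i\Gr(d_i,W)$.
\begin{enumerate}
\item[(G1)] Semistable configurations form an abelian category of finite length, whose simple objects are the stable ones. Each $\Delta^\V$ is multiplicative in short exact sequences.
\item[(G2)] The $\Delta^\V$ of level $q$ span the $\SL(W)$-invariant sections of $\LL^q$. In particular $M$ is semistable if and only if some $\Delta^\V(M)\neq0$, and the determinants separate stable configurations.
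\item[(G3)] After a finite extension of the field, a semistable configuration over $\C((t))$ has a lattice with semistable reduction.
\end{enumerate}

\subsection{Tight necklaces}
Extend the $U_i$ periodically, and let $\tau$ be the shift $(\tau a)_i=a_{i+n}$.

\begin{definition}\label{def:tight}
A configuration $M$ \emph{has necklace $w$} if there are decompositions into lines $W=\bigoplus_{a\in w}W_{i,a}$, for $i\in\Z$, with $W_{i+n,a}=W_{i,\tau a}$ and
\[
U_i=\bigoplus_{a_i=1}W_{i,a},\qquad
W_{i-1,a}=W_{i,a}\ \text{ if }a_i=1,\qquad
W_{i-1,a}\equiv W_{i,a}\bmod U_i\ \text{ if }a_i=0 .
\]
If moreover $M$ is stable and $\cro(w,w)=r^2-1$, we call both $M$ and $w$ \emph{tight}.
\end{definition}

\begin{example}
For $\Gr(3,6)$, let $U_1=U_2$, $U_3=U_4$ and $U_5=U_6$ be three distinct lines in $\C^2$. This configuration is tight, with necklace $w=110011\,001100$. Its determinant is the cluster variable $P_{124}P_{356}-P_{123}P_{456}$. We have $\cro(w,110010)=2$ and $\cro(w,101010)=3$. So this variable is compatible with $P_{125}$ but not with $P_{135}$.
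\end{example}

\subsection{Vector bundles on a cycle of projective lines}
Let $X$ be a cycle of projective lines $X_1,\dots,X_n$, where $X_i$ joins node $i-1$ to node $i$, and node $n$ is node $0$. Fix a smooth point on each $X_i$. Let $E(M)$ be the sheaf of sections of $W\otimes\OO_X$ that have at most a simple pole at the $i$th point, with residue in $U_i$. It restricts to $\OO(1)^{d_i}\oplus\OO^{r-d_i}$ on $X_i$, and its fibre at each node is $W$.

For two configurations $M,M'$ put
\[
\pp_i=\{f\in\Hom(W,W'): fU_i\subset U_i'\},\qquad
\nn_i=\Hom(W/U_i,U_i')\subset\pp_i .
\]
Under the trace pairing, $\pp_i(M,M')^\perp=\nn_i(M',M)$. Evaluation at the nodes gives
\[
\Hom(E(M),E(M'))=\{(f_0,\dots,f_n): f_n=f_0,\ f_i\in\pp_i,\ f_i-f_{i-1}\in\nn_i\}.
\]
The tuple of \emph{jumps} $f_i-f_{i-1}$ lies in
\[
Z(M,M')=\Big\{\nu\in\bigoplus\nn_i:\ \sum\nu_i=0\Big\}.
\]
Let $\delta(M,M')$ be the codimension in $Z(M,M')$ of the space of all jumps.

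For bundles $E,E'$ that restrict to sums of $\OO$ and $\OO(1)$ on each component, define
\[
\kappa(E,E')=\sum_i(r-d_i)d_i'-rr'-\dim\Hom(E,E').
\]
This is additive in each argument. The annihilator of $\sum\nn_i$ is $\Hom(M',M)$, and the morphisms without jumps form $\Hom(M,M')$. Therefore
\begin{equation}\label{eq:delta}
\delta(M,M')=\kappa(E(M),E(M'))+\dim\Hom(M,M')+\dim\Hom(M',M).
\end{equation}

A tuple $\eta\in\End(W)^n$ defines the first order deformation $(1+\epsilon\eta_i)U_i$ of $M$. It is trivial up to isomorphism exactly when $\sum\tr(\phi_i\eta_i)=0$ for all $\phi\in Z(M,M)$.

We use the classification of vector bundles on $X$ (\cite{DG}, \cite[Theorem 3.15]{BBDG}). The indecomposable bundles of the above type are
\[
B(w,\mu,h)=\pi_*(L\otimes F_h).
\]
Here $w$ is a necklace of rank $r$, and $\pi$ is the connected \'etale cover of $X$ of degree $r$. The line bundle $L$ has multidegree $w$ and gluing parameter $\mu\in\C^*$, and $F_h$ is the indecomposable unipotent bundle of rank $h$. Definition \ref{def:tight} says that $M$ has necklace $w$ exactly when $E(M)\cong B(w,\mu,1)$ for some $\mu$.

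To \emph{twist} a bundle by a scalar $\lambda$ is to multiply its gluing map at node $0$ by $\lambda$. This replaces $\mu$ by $\lambda^r\mu$. The line bundle $\det E(M)$ depends only on the $d_i$.

\begin{lemma}\label{lem:kappa}
The crossing number is symmetric. We have
\[
\kappa(B(w,\mu,1),B(w',\mu',1))=\cro(w,w')-rr'-\varepsilon,
\]
where $\varepsilon=1$ if $(w,\mu)=(w',\mu')$ and $\varepsilon=0$ otherwise. For $B=B(w,\mu,h)$ we have $\kappa(B,B)=h^2(\cro(w,w)-r^2)-h$.
\end{lemma}

\begin{proof}
The fibre product of the two covers is a union of cycles, one for each $\tau$-orbit of pairs $(a,b)$. Morphisms are sections of a line bundle on it, with degrees $b_i-a_i$.

Consider a cycle with $a\ne b$ and list its nonzero degrees in cyclic order. There is one independent section for each consecutive pair $(+1,+1)$, and there are $h^2$ in the unipotent case. The sum $\sum(r-d_i)d_i'$ counts all the entries $+1$. The crossing number counts the consecutive pairs $(+1,-1)$, which are as numerous as the pairs $(-1,+1)$. Finally, the cycle with $a=b$ contributes $\varepsilon$ sections, or $\dim\End F_h=h$ in the unipotent case.
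\end{proof}

A \emph{gallery} is a sequence of complete flags in which consecutive flags differ in exactly one member.

\begin{lemma}\label{lem:gallery}
For every necklace, $\cro(w,w)\equiv r-1\pmod 2$. If $M$ has necklace $w$, there is a closed gallery in $W$ of length $\cro(w,w)$ such that each $U_i$ is a member of one of its flags.
\end{lemma}

\begin{proof}
At time $i$, list the sequences $a\in w$ in decreasing lexicographic order of $(a_{i+1},a_{i+2},\dots)$. The permutation comparing times $i-1$ and $i$ has one inversion for each triple $(a,b,i)$ counted by $\cro(w,w)$. The product of these $n$ permutations is an $r$-cycle, which gives the parity.

Let $G_i$ be the flag spanned by the lines $W_{i,a}$ in the order at time $i$. Then $G_n=G_0$, and $U_i$ is a member of $G_{i-1}$. By Definition \ref{def:tight}, $G_{i-1}$ is also spanned by the lines $W_{i,a}$, taken in the order at time $i-1$. So a reduced word for the comparing permutation joins $G_{i-1}$ to $G_i$.
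\end{proof}

\begin{lemma}\label{lem:tight}
A stable $M$ is tight if and only if $\delta(M,M)=0$ and $E(M)$ is indecomposable. A tight configuration is determined by its necklace. For non-isomorphic tight $M,M'$ we have $\delta(M,M')=\cro(w,w')-rr'$.
\end{lemma}

\begin{proof}
Let $E(M)=B(w,\mu,h)$, with $w$ of rank $r_0$. Since $\End M=\C$, the condition $\delta(M,M)=0$ reads $h^2(\cro(w,w)-r_0^2)-h=-2$. So $h$ divides $2$. If $h=2$ then $\cro(w,w)=r_0^2$, which has the wrong parity. If $h=1$, the condition is $\cro(w,w)=r_0^2-1$.

If tight $M,M'$ have the same necklace, then $\kappa(E(M),E(M'))<0$. By \eqref{eq:delta} there is a nonzero morphism between them in some direction, so $M\cong M'$. The last claim follows from \eqref{eq:delta} and Lemma \ref{lem:kappa}.
\end{proof}

We call tight configurations $M,M'$ \emph{compatible} if $\delta(M,M')=0$. For $M\not\cong M'$ this means that their necklaces are weakly separated. The $n$ configurations of rank one given by cyclic intervals are called \emph{frozen}. A sequence crosses a cyclic interval at most once per period, so frozen configurations are compatible with every tight configuration.

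\section{Background on cluster algebras}

We follow \cite{FZ1}. A seed with cluster $(x_1,\dots,x_m)$ has an exchange relation $x_ix_i'=A_i+B_i$ for each mutable $i$. Here $A_i,B_i$ are monomials in the other variables, and $y_i=A_i/B_i$ is the exchange ratio. Put $D_{ij}=v_j\cdot\partial/\partial v_i$. The standard Poisson bracket on matrices restricts to $R$ as
\[
\{f,g\}=\sum_{i,j}\sgn(j-i)\,D_{ij}f\cdot D_{ji}g .
\]
For nonzero $x\in R$, let $\xi_x$ be the derivation $f\mapsto\{f,x\}/(2x)$. We call $f,g$ \emph{log-canonical} if $\{f,g\}\in\C fg$. We use the following known results.

\begin{enumerate}
\item[(C1)] The ring $R$ is a cluster algebra, with a cluster of Pl\"ucker coordinates and with the cyclic intervals as frozen variables \cite{Sc}. Every element of $R$ is a Laurent polynomial in every cluster \cite{FZ1}. Cluster variables are homogeneous, irreducible and pairwise non-proportional \cite{GLS}.
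\item[(C2)] The variables of a cluster are pairwise log-canonical. The $y_i$ have multidegree zero, and $\{y_i,x_j\}=c\,\delta_{ij}\,y_ix_j$ for a constant $c\neq0$. This is the semiclassical limit of the quantum cluster structure of \cite{GL}; see also \cite{GSV}.
\item[(C3)] In any seed, a cluster variable $x$ is a Laurent monomial times a polynomial in the $y_i$ with constant term $1$. A mutable variable $x_j$ lies in a common cluster with $x$ if and only if this polynomial does not involve $y_j$ \cite{FG}.
\end{enumerate}

The $m-n$ ratios $y_i$ span a subgroup of finite index in the Laurent monomials of multidegree zero. So (C2) has three consequences. First, a Laurent monomial of multidegree zero that Poisson-commutes with the whole cluster is constant. Second, a homogeneous element of $R$ that is log-canonical with a whole cluster is a monomial in it. Third, if $x$ is frozen then $\xi_x$ is a combination of degree derivations.

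\section{Every tight configuration has a nonzero determinant}\label{sec:nonzero}

Stability gives a nonzero determinant at some level. In this section we show that for tight configurations, level one is enough. The idea is to reduce modulo $p$ and to apply the Cartier operator to an invariant of level $p$.

\begin{proposition}\label{prop:nonzero}
If $M$ is tight, then $x_M\neq0$.
\end{proposition}

\begin{proof}
We may assume $r\ge2$. Let $G=\mathrm{PGL}(W)$ and $\ell=r^2-1=\dim G$. Let $y_0$ be the closed gallery of length $\ell$ from Lemma \ref{lem:gallery}. Let $Y$ be the variety of all sequences of flags $(F_0,\dots,F_\ell)$ in which $F_{s-1}$ and $F_s$ agree outside the dimension where they differ in $y_0$. It is a tower of $\mathbb P^1$-bundles over $\Fl=\Fl(W)$. Reading off the members in the positions of the $U_i$ maps $Y$ to $\prod\Gr(d_i,W)$. We pull back $\LL$ along this map.

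Prefixing a reduced word for the longest permutation gives a Bott--Samelson variety birational to $Y$. On a Bott--Samelson variety, every section of a product of nonnegative powers of the Pl\"ucker bundles of the steps is restricted from the product of Grassmannians \cite[Theorem 6]{LLM}. So every section of $\LL$ on $Y$ comes from $\prod\Gr(d_i,W)$. By complete reducibility and (G2), it suffices to find an invariant section of $\LL$ on $Y$ that is nonzero at $y_0$.

\emph{Step 1: a smooth quotient.} Polarize $Y$ by a high power of $\LL$, tensored with an ample bundle that gives generic weights to all members of all the flags. Then every semistable point is stable and maps to a semistable configuration, and $y_0$ is stable. The stabilizers of stable points are finite and connected, hence trivial. So the quotient $Q$ is smooth and projective of dimension $\dim\Fl$, and $\LL$ descends to $Q$.

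An invariant section $s$ on the stable locus extends to $Y$. Indeed, for suitable $q$ the determinants of level $q$ have no common zero on $Q$. Then $s^q$ is integral over the ring they generate, and $Y$ is normal.

\emph{Step 2: an anticanonical section.} Let $\partial_s$ be the divisor $F_{s-1}=F_s$, and let $\rho(F)=\bigotimes_j(\det F^j)^{-1}$. The relative tangent bundle of step $s$ is $\OO(\partial_s)\otimes\rho(F_s)\otimes\rho(F_{s-1})^{-1}$. Hence $\omega_Y^{-1}=\OO(\sum\partial_s)\otimes\rho(F_0)\otimes\rho(F_\ell)$. Multiply the equation of $\sum\partial_s$ by $\prod_j\det(F_0^j\oplus F_\ell^{r-j}\to W)$. The result is an invariant anticanonical section, which descends to an anticanonical section $\sigma$ on $Q$.

The map $(F_0,F_\ell):Y\to\Fl\times\Fl$ is smooth at $y_0$. To see this, fix $F_0$. For each $s$ we may move $F_s,\dots,F_\ell$ by the parabolic subgroup fixing the common part of $F_{s-1}$ and $F_s$. The Lie algebras of these subgroups span $\End W$, since an element orthogonal to all of them is a nilpotent endomorphism of $M$.

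Thus the locus $F_\ell=F_0$ is smooth of dimension $\ell$ at $y_0$, and agrees there with the orbit $Gy_0$. Take a slice to the orbit on which $F_0$ is the standard flag, and write $F_\ell=uF_0$ with $u$ lower unitriangular. The entries $u_{ab}$, $a>b$, are \'etale coordinates on $Q$ at $y_0$. In these coordinates $\sigma$ is a unit times $\Gamma=\prod_{j=1}^{r-1}\Gamma_j$, where $\Gamma_j$ is the minor of $u$ in rows $j+1,\dots,r$ and columns $1,\dots,r-j$.

\emph{Step 3: the Cartier operator.} The levels at which some invariant is nonzero at $M$ have greatest common divisor $1$. Indeed, let a root of unity $\zeta$ satisfy $\zeta^q=1$ for all such levels $q$. Then multiplication by $\zeta$ preserves the closed $\SL(W)$-orbit of a lift of $M$ to the affine cone. But the stabilizer of $M$ consists of scalars, which act trivially on $\LL$. So $\zeta=1$. We may therefore fix sections of two consecutive levels that are nonzero at $y_0$.

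Spread out all the data and reduce modulo a large prime $p$, so that $H^0(Q,\LL)$ commutes with reduction. A product of our two sections gives $f\in H^0(\LL^p)$ with $f(y_0)\neq0$. The section $\sigma^{p-1}$ defines a $p^{-1}$-linear map $H^0(\LL^p)\to H^0(\LL)$ \cite[\S1.3]{BK}. The value at $y_0$ of the image of $f$ is the $p$th root of the coefficient of $\prod u_{ab}^{p-1}$ in $f\sigma^{p-1}$.

For the grading $\deg u_{ab}=a-b$, the polynomial $\Gamma$ is homogeneous of the same degree as $\prod u_{ab}$. So only the constant terms of $f$ and of the unit contribute. Now give $u_{ab}$ the weight $(a-b)^2$. The unique term of least weight in $\Gamma_j$ is $\prod_{a-b=j}u_{ab}$. So $\prod u_{ab}^{p-1}$ has coefficient $1$ in $\Gamma^{p-1}$. Hence $\LL$ has a section that is nonzero at $y_0$ modulo $p$, and therefore also over $\C$.
\end{proof}

\section{Hamiltonian flows preserve tightness}

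In this section we prove Theorem \ref{thm:flow}, which produces new tight configurations from old ones. We first show that the flow of $\xi_{x_N}$ on a determinant $x_M$ amounts to twisting the summands of $E(M)$. We then show that the configuration breaks into tight pieces when the twisting parameters go to infinity.

If $\Delta^\V(M)\ne0$, let $\Pi_i$ be the projectors of the decomposition $W\otimes V=\bigoplus U_i\otimes L_i$. Put $p_i=\tr_V\Pi_i\in\End W$ and $Q_i^M=\tr_W\Pi_i\in\End V$.

\subsection{The Poisson bracket of two determinants}
Moving the basis of each $U_i$ by $1+\epsilon\eta_i$ changes $\log\Delta^\V(M)$ at the rate $\partial_\eta\log\Delta^\V(M)=\sum\tr(p_i\eta_i)$. If $\eta$ is a trivial deformation, this rate is $q$ times a constant independent of $\V$. Likewise, moving the basis of each $L_i$ by $1+\epsilon Y_i$ gives the rate $\sum\tr(Q_i^MY_i)$.

For semistable $N$, let $\xi_N$ be the vector field $Y_i=\frac12\sum_j\sgn(j-i)Q_j^N$. It is defined on the test spaces with $\Delta^\V(N)\neq0$. At level one it acts on determinants as $\xi_{x_N}$, and we use the same symbol for both.

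\begin{lemma}\label{lem:bracket}
Let $M,N$ be semistable, with $\Hom(M,N)=\Hom(N,M)=0$ and $\delta(M,N)=0$. There are first order deformations $\eta$ of $M$ and $\eta'$ of $N$ with the following properties.
\begin{enumerate}
\item[(a)] Whenever both determinants are nonzero,
\[
2\,\xi_N\log\Delta^\V(M)=\partial_\eta\log\Delta^\V(M)-\partial_{\eta'}\log\Delta^\V(N).
\]
\item[(b)] Let $f\in\End E(M)$ have jumps $\phi$. Then $\sum\tr(\phi_i\eta_i)$ equals $0$ if $f$ is nilpotent, and equals $2\kappa(\im f,E(N))$ if $f$ is idempotent. The same holds for $\eta'$, with $M$ and $N$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Primes refer to $N$. Put $\HH=\Hom(W,W')$ and $\nn=\bigoplus\nn_i$. We first find operators $K_i\in\End\HH$ such that
\begin{equation}\label{eq:K}
\big(K_i-K_j+\sgn(i-j)\big)\,\nn_j\subset\pp_i\qquad\text{for all }i,j.
\end{equation}
Let $S_i(\nu)=\sum_j\sgn(i-j)\nu_j$. For $\nu\in Z(M,N)$ we have $S_i(\nu)\equiv2(\nu_1+\dots+\nu_i)$ modulo $\pp_i$. Since $\delta(M,N)=0$, there is a linear map $A:Z(M,N)\to\HH$ with $S_i\equiv A$ modulo $\pp_i$ for all $i$. Extend it to $\nn$ as $A(\nu)=\sum A_j\nu_j$.

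Modulo $\pp_i$, the map $S_i-A$ vanishes on $Z(M,N)$, so it has the form $-B_i(\sum\nu_j)$. Thus $B_i-A_j+\sgn(i-j)$ maps $\nn_j$ into $\pp_i$. The case $i=j$ allows us to choose $K_i$ equal to $A_i$ on $\nn_i$ and congruent to $B_i$ modulo $\pp_i$. This gives \eqref{eq:K}.

Identify $\End\HH$ with $\HH\otimes\Hom(W',W)$. If $K_i=\sum_\alpha S_\alpha\otimes T_\alpha$, set $\eta_i=\sum T_\alpha S_\alpha$ and $\eta_i'=\sum S_\alpha T_\alpha$. The transposes of the $K_i$ satisfy \eqref{eq:K} for the pair $(N,M)$. So the construction is symmetric.

(a) Put $h_{ij}(S\otimes T)=\tr(S\,\Pi_i\,T\,\Pi_j')$. Then
\[
h_{ij}(\mathrm{id})=\tr(Q_i^MQ_j^N),\quad \sum_jh_{ij}(S\otimes T)=\tr(p_iTS),\quad \sum_ih_{ij}(S\otimes T)=\tr(p_j'ST).
\]
Let $i\ne j$. If $S\in\pp_i$ then $\Pi_j'S\Pi_i=0$, and if $T\in\nn_j^\perp$ then $\Pi_iT\Pi_j'=0$. So $h_{ij}$ kills every operator that maps $\nn_j$ into $\pp_i$. By \eqref{eq:K},
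\[
\sgn(j-i)\tr(Q_i^MQ_j^N)=h_{ij}(K_i)-h_{ij}(K_j).
\]
This also holds for $i=j$. Summing over $i$ and $j$ gives (a).

(b) For $\nu\in\nn$ put $T_i(\nu)=\frac12\sum_j(K_i-K_j+\sgn(i-j))\nu_j\in\pp_i$. Our hypotheses identify $\Hom(E(M),E(N))$ with $Z(M,N)$. The morphism with jumps $\nu$ has $i$th component $T_i(\nu)+\frac12\nu_i$. Since $\nu_i\phi_i=0$, composition with $f$ is the restriction to $Z(M,N)$ of
\[
\Phi:\nn\to\nn,\qquad \Phi(\nu)_i=\nu_if_i+T_i(\nu)\phi_i .
\]
As $T_i(\nu)$ does not involve $\nu_i$, we have $\tr\Phi=\sum d_i'\tr(f_i|W/U_i)$.

The sum map identifies $\nn/Z(M,N)$ with $\HH$, because $\Hom(N,M)=0$. We have $\sum\phi_i=0$, and $\nu_j(\sum_{i>j}\phi_i-\sum_{i<j}\phi_i)=2\nu_j(f_0-f_j)$. So $\Phi$ induces on $\HH$ the map $S\mapsto Sf_0+\frac12\sum_i(K_iS)\phi_i$. Comparing traces gives
\[
\tfrac12\sum_i\tr(\phi_i\eta_i)=\sum_id_i'\tr(f_i|W/U_i)-r'\tr f_0-\tr\big(f\,|\Hom(E(M),E(N))\big).
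\]
Both claims follow.
\end{proof}

If $N$ is tight, every element of $Z(N,N)$ is the tuple of jumps of a nilpotent endomorphism of $E(N)$. So $\eta'$ is trivial. Applying this on both sides gives the following.

\begin{corollary}\label{cor:logcan}
The determinants of compatible tight configurations are log-canonical.
\end{corollary}

\subsection{Limits of twisted configurations}

\begin{lemma}\label{lem:limit}
Let $K$ be a finite extension of $\C((t))$. Let $M$ be a configuration over $K$ that is stable over $\overline K$ and has $\delta(M,M)=0$. Suppose $E(M)$ is a direct sum of indecomposable bundles defined over $\C$, of ranks $r_s$, twisted by scalars $\lambda_s\in K^*$. Suppose that no proper nonempty subsum of $\sum_s r_s\operatorname{val}(\lambda_s)$ vanishes. Then every composition factor of a semistable reduction of $M$ is tight.
\end{lemma}

\begin{proof}
We enlarge $K$ when needed, and write $\mathfrak o$ for its valuation ring. Let $\Lambda$ be a lattice with semistable reduction. Choose $\V$ over $\C$ whose determinant is nonzero on that reduction.

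Let $\mathbb A$ be the free algebra on symbols for the matrix entries of the $\Pi_i$ with respect to $V$. These entries are operators on $W$, so every configuration with $\Delta^\V\ne0$ is an $\mathbb A$-module. The module determines the configuration, and its submodules are the subobjects in the sense of (G1). Let $\A\subset\End\Lambda$ be the $\mathfrak o$-algebra generated by the image of $\mathbb A$. By Burnside's theorem it is a lattice in $\End W$.

Under a deformation $\eta$, the projector $\Pi_l$ changes by $[\sum_i\eta_i\Pi_i,\Pi_l]$. So for each $a\in\mathbb A$ there are $\phi_i\in\mathbb A$, independent of the configuration, such that $\tr a$ changes by $\sum\tr(\phi_i\eta_i)$. On any configuration $S$ with $\Delta^\V(S)\ne0$ we have $\phi(S)\in Z(S,S)$, since trivial deformations preserve $\tr a$.

If $S$ is stable, every element of $Z(S,S)$ arises from some $a$. Indeed, take a nontrivial deformation $\rho+\epsilon D$ of the simple module $\rho$. Since all derivations of $\End W_S$ are inner, $D(\ker\rho)$ is a nonzero ideal. It contains the identity, so the deformation changes some trace.

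Fix $a$. Since $\delta(M,M)=0$, there is $f\in\End E(M)$ with jumps $\phi_i\in\A$. We normalize it by $\tr f_0=0$. As $f_i$ preserves $U_i$, the deformations $\eta_i=f_0$ and $\eta_i=f_0-f_i\in\A$ agree. Hence $[f_0,\A]\subset\A$. So the differences of the eigenvalues of $f_0$ are integral, and $f_0$ is integral over $\mathfrak o$.

The lattice $\Lambda'=\mathfrak o[f_0]\Lambda$ is then preserved by $\A$ and by all the $f_i$. Its reduction $\overline M$ has $\Delta^\V\neq0$. By the Brauer--Nesbitt theorem it has the same composition factors as the reduction of $\Lambda$.

The reduction $\bar f_0$ has only one eigenvalue. Otherwise Hensel's lemma gives a nontrivial idempotent in $\mathfrak o[f]$, which splits the bundle over $\mathfrak o$. The determinant of a summand then has a unit as its gluing parameter. By the Krull--Schmidt theorem, this gives a vanishing subsum, which we excluded.

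Commutation with $\bar f_0$ is a derivation of the image of $\A$ in the endomorphisms of the reduced lattice. It therefore preserves the radical and kills the central idempotents of the semisimple quotient. So $\bar f$ preserves the radical filtration of $\overline M$, and the isotypic pieces $S^{\oplus b}$ of its layers.

On such a piece, $\bar f$ has jumps $\phi(S)\otimes1$. A diagonal block of it is an element $g\in\End E(S)$ with jumps $\phi(S)$. The difference $\bar f-g\otimes1$ has no jumps, so it equals $1\otimes c$ for some matrix $c$. Hence $g_0$ has only one eigenvalue.

Letting $a$ vary, we conclude that $\delta(S,S)=0$ and that $\End E(S)$ has no nontrivial idempotent. By Lemma \ref{lem:tight}, $S$ is tight.
\end{proof}

\subsection{The flow of a compatible collection}

\begin{theorem}\label{thm:flow}
Let $N_1,\dots,N_p$ be distinct, pairwise compatible tight configurations. Write $x_j=x_{N_j}$ and $\xi_j=\xi_{N_j}$. Let $P$ be tight, and put $a_j=\delta(P,N_j)$. Then $x_P\prod x_j^{a_j}$ is a finite sum $\sum u_\alpha$ of joint eigenvectors $u_\alpha\in R$ of the $\xi_j$, with distinct weights $\alpha\in\C^p$. Moreover:
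\begin{enumerate}
\item[(a)] The differences of the weights are rational. They span the coordinate subspace indexed by $\{j:a_j>0\}$.
\item[(b)] If $\alpha$ is a vertex of the convex hull of the weights, then $u_\alpha$ is a product of determinants of tight configurations.
\end{enumerate}
\end{theorem}

\begin{proof}
The $\xi_j$ commute, by Corollary \ref{cor:logcan} and the Jacobi identity. If $a_j=0$, then $x_P\prod x_l^{a_l}$ is an eigenvector of $\xi_j$, and we may discard $N_j$. So assume $p\ge1$ and all $a_j>0$. In particular $P\not\cong N_j$.

\emph{Step 1: a family of twisted configurations.} Let $M^{\mathrm{sp}}=P\oplus\bigoplus N_j^{a_j}=(W;U_i)$. We call $P$ and the $N_j^{a_j}$ its \emph{blocks}. For $\nu\in\bigoplus\nn_i(M^{\mathrm{sp}},M^{\mathrm{sp}})$ put
\[
g_0=1,\qquad g_i=g_{i-1}(1+\nu_i),\qquad M(\nu)=(W;g_iU_i).
\]
If $g_n$ is a scalar on each block, the $g_i$ identify $E(M(\nu))$ with the corresponding blockwise twist of $E(M^{\mathrm{sp}})$.

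For each $j$, choose $a_j$ elements of $Z(P,N_j)$ that form a basis modulo jumps. Assemble them into a tuple $\nu^0$ of maps from $P$ to $\bigoplus N_j^{a_j}$. Then $g_n=1$, and $M_0=M(\nu^0)$ is an extension with subobject $\bigoplus N_j^{a_j}$ and quotient $P$. So $x_{M_0}=x_P\prod x_j^{a_j}$, which is nonzero by Proposition \ref{prop:nonzero}.

A nonzero morphism $M_0\to N_j$ would make a nontrivial combination of the chosen elements into a tuple of jumps. So $\Hom(M_0,N_j)=0$. It follows that $\End M_0=\C$, and that every proper subobject of $M_0$ lies in $\bigoplus N_j^{a_j}$.

The differential of $\nu\mapsto g_n\in\SL(W)$ at $\nu^0$ has image $\sum\nn_i(M_0,M_0)=(\End M_0)^\perp$. So this map is a submersion there. For $z\in\C^p$ near $0$ we thus obtain configurations $M_z$ for which $g_n=D(z)$, where
\[
D(z)=e^{-z_j/r_j}\ \text{ on }N_j^{a_j},\qquad D(z)=e^{\sum a_jz_j/r_P}\ \text{ on }P .
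\]
Here $r_j$ and $r_P$ are the ranks. We may take $M_z$ to be algebraic in the $e^{z_j}$.

For generic $z$ near $0$, the configuration $M_z$ is stable. Indeed, a proper nonzero subobject $S$ of $M_z$ is close to a subobject $\bigoplus N_j^{a_j'}$ of $M_0$. Choose a retraction of $M^{\mathrm{sp}}$ onto that subobject. It induces a map from $E(S)$ to the twist of $\bigoplus E(N_j)^{a_j'}$, which is an isomorphism by continuity. Comparing determinant bundles gives $\sum a_j'z_j\in2\pi i\Z$, which fails for generic $z$.

For generic $z$, Lemma \ref{lem:kappa} gives
\[
\kappa(E(M_z),E(N_j))=a_j-a_j=0,\qquad
\kappa(E(M_z),E(M_z))=-2+\sum_j(2a_j^2-2a_j^2)=-2 .
\]
So $\delta(M_z,N_j)=\delta(M_z,M_z)=0$ by \eqref{eq:delta}.

\emph{Step 2: the family follows the flow.} Let $\zeta_i=(\partial g_i/\partial z_j)g_i^{-1}$, so that $\zeta$ is the deformation $\partial M_z/\partial z_j$. Then $\zeta_0=0$ and $\zeta_i-\zeta_{i-1}\in\nn_i(M_z,M_z)$. For $f\in\End E(M_z)$ with jumps $\phi$, summation by parts gives
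\[
\sum_i\tr(\phi_i\zeta_i)=\tr\big(f_0\,\partial_{z_j}\log D\big).
\]
The right side vanishes on the radical of $\End E(M_z)$. On a primitive idempotent it equals $a_j$, $-1$ or $0$, according as the image is a twist of $E(P)$, of $E(N_j)$, or of another $E(N_l)$. In each case this value is $\kappa(\im f,E(N_j))$.

The radical and the primitive idempotents span $\End E(M_z)$, and $\delta(M_z,M_z)=0$. So Lemma \ref{lem:bracket}(b), for the pair $(M_z,N_j)$, shows that $\eta-2\zeta$ is trivial. Since $\eta'$ is also trivial, Lemma \ref{lem:bracket}(a) gives
\begin{equation}\label{eq:pde}
\xi_j\,\Delta^\V(M_z)=\big(\partial_{z_j}+q\,\gamma_j(z)\big)\,\Delta^\V(M_z).
\end{equation}
Here $\gamma_j$ is independent of $\V$ and of its level $q$. We work on a small ball on which the $\gamma_j$ are holomorphic.

Let $H_q$ be the span of the functions $z\mapsto\Delta^\V(M_z)$ of level $q$. It is finite dimensional, and $H_1\ne0$. It is closed under differentiation with respect to $\V$. By \eqref{eq:pde}, it is therefore preserved by $\partial_{z_j}+q\gamma_j$.

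On $H_1$, the commutator of two of these operators is multiplication by a function. That function is constant because $H_1$ is finite dimensional, and it is zero because a commutator has trace zero. So after rescaling the bases of $M_z$ we may assume all $\gamma_j=0$.

Now each $H_q$ consists of exponential polynomials, and $H_1$ contains a pure exponential. Divide $H_q$ by its $q$th power. The resulting exponential polynomials are algebraic in the $e^{z_j}$, so they are combinations of $e^{\alpha\cdot z}$ with $\alpha$ rational. In summary,
\begin{equation}\label{eq:exp}
\Delta^\V(M_z)=h(z)^q\sum_{\alpha\in\mathcal N_q}e^{\alpha\cdot z}u_\alpha^\V ,
\end{equation}
for a function $h$ and finite sets $\mathcal N_q\subset\Q^p$. We omit the terms that vanish for all $\V$. At level one, \eqref{eq:pde} shows that $u_\alpha\in R$ is a joint eigenvector, of weight $\alpha$ plus a fixed vector. Continuing \eqref{eq:exp} to $z=0$ gives the required decomposition of $x_{M_0}$.

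\emph{Step 3: limits.} Fix $z^0$ with $M_{z^0}$ stable and generic. Take $c\in\Z^p$ such that $\sum a_j'c_j\ne0$ for all nonzero integer vectors $a'$ with $0\le a_j'\le a_j$. Substitute $z=z^0+c\log t$ and continue algebraically to $t=0$. We obtain a configuration over a finite extension of $\C((t))$.

The numbers $r_s\operatorname{val}(\lambda_s)$ are $-c_j$ for each copy of $N_j$, and $\sum a_jc_j$ for $P$, up to a common factor. So Lemma \ref{lem:limit} applies. By Proposition \ref{prop:nonzero}, the level one determinant of a semistable reduction is nonzero, and it is a product of determinants of tight configurations.

Suppose $c$ separates the points of $\mathcal N_1$. By \eqref{eq:exp}, this determinant is then the $u_\alpha$ for which $c\cdot\alpha$ is least. Every vertex occurs for some such $c$. This proves (b).

In a basis of the semistable lattice, all determinants are integral, and some determinant of level one is a unit. Hence $\min_{\mathcal N_q}c\cdot\alpha\ge q\min_{\mathcal N_1}c\cdot\alpha$ for a dense set of directions $c$. So $\mathcal N_q\subset q\cdot\operatorname{conv}\mathcal N_1$ for all $q$.

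Suppose that $c\cdot\alpha$ were constant on $\mathcal N_1$ for some $c\ne0$. By \eqref{eq:exp} and (G2), the stable configurations $M_{z^0+sc}$ would be isomorphic for all small $s$. But their bundles are not isomorphic. This proves (a).
\end{proof}

In a domain graded by a torsion-free abelian group, the factors of a graded element are graded. We use this repeatedly.

\begin{corollary}\label{cor:converse}
Let $N$ and $P$ be tight.
\begin{enumerate}
\item[(a)] The derivation $\xi_N$ is diagonalizable on $R[1/x_N]$. Every factor of an eigenvector is an eigenvector.
\item[(b)] $P$ and $N$ are compatible if and only if $x_P$ and $x_N$ are log-canonical.
\item[(c)] A homogeneous element of $R$ that is log-canonical with every Pl\"ucker coordinate is a monomial in the frozen variables.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Theorem \ref{thm:flow} to the Pl\"ucker coordinates, which generate $R$. Part (b) follows from Theorem \ref{thm:flow}(a) and Corollary \ref{cor:logcan}. In (c), the element is a monomial in a Pl\"ucker cluster. By (a) and (b), each of its factors $P_I$ has $I$ weakly separated from all other $k$-subsets. So $I$ is a cyclic interval.
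\end{proof}

\section{Every maximal collection has $k(n-k)+1$ elements}

In this section we prove the first two claims of Theorem B. A \emph{collection} is a set of distinct, pairwise compatible tight configurations.

We shall twice \emph{enlarge} the Grassmannian to $\Gr(k,2n)$. This means inserting a new index after each old one, with $U=0$ at the new indices. It preserves tightness, crossing numbers, determinants and brackets. Every frozen variable of $\Gr(k,2n)$ involves a new index.

\begin{lemma}\label{lem:indep}
Let $\CC$ be a collection.
\begin{enumerate}
\item[(a)] The $x_C$, for $C\in\CC$, are algebraically independent. In particular $|\CC|\le m$.
\item[(b)] The $\xi_C$ for non-frozen $C\in\CC$, together with the degree derivations, are linearly independent over the fraction field of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $C$ \emph{crossed} if it is incompatible with some configuration of rank one. Suppose that a complex combination $\sum c_C\xi_C$ over crossed $C$ equals a combination of degree derivations. If $c_C\neq0$, choose $P$ of rank one with $\delta(P,C)>0$. By Theorem \ref{thm:flow}(a), $x_P$ is not an eigenvector of $\sum c_C\xi_C$. This is a contradiction.

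So the $\xi_C$ with $C$ crossed, and the degree derivations, are independent over $\C$. They commute and are diagonalizable on $R[1/\prod x_C]$. Evaluating them on joint eigenvectors with independent weights shows that they are independent over the fraction field. In particular, the differentials $dx_C$ of the crossed $C$ are independent.

By Corollary \ref{cor:converse}(c), if $C$ is not crossed then $x_C$ is a monomial in the frozen variables. After enlarging, every $C\in\CC$ is therefore crossed. This proves (a). Now apply (a) to one tight configuration together with the frozen ones. It shows that every non-frozen tight configuration is crossed, which proves (b).
\end{proof}

\begin{proposition}\label{prop:pure}
Let $\Ss$ be a maximal collection. Then $|\Ss|=m$, and every element of $R$ is a Laurent polynomial in the $x_C$, $C\in\Ss$. Distinct Laurent monomials have distinct weights for the derivations of Lemma \ref{lem:indep}(b).
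\end{proposition}

\begin{proof}
Grade $R[1/\prod x_C]$ by these weights, and order the weights lexicographically by real and imaginary parts. The Poisson bracket respects the grading. Let $P_1,\dots,P_m$ be a Pl\"ucker cluster, and let $z_i$ be the lowest component of $P_i$.

By Theorem \ref{thm:flow}(b), a monomial in the $x_C$ times $z_i$ is a product of determinants of tight configurations. Each of these determinants is a joint eigenvector. By Corollary \ref{cor:converse}(b) and maximality, each of these configurations lies in $\Ss$. So $z_i$ is a Laurent monomial in the $x_C$.

The $z_i$ have the same multidegrees and the same log-canonical constants as the $P_i$. So if $\prod z_i^{c_i}$ is constant, then $\prod P_i^{c_i}$ has multidegree zero and commutes with the whole cluster. This forces $c=0$. Thus the $z_i$ are multiplicatively independent, and $|\Ss|=m$.

We now have $m$ independent derivations and $m$ independent differentials $d\log x_C$. The matrix of their pairings is invertible, which is the last claim.

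It follows that distinct Laurent monomials in the $P_i$ have lowest components of distinct weights. By (C1), the lowest component of any element of $R$ is then a Laurent monomial in the $z_i$. So every joint eigenvector is a Laurent monomial in the $x_C$.
\end{proof}

The proof also shows that the log-canonical constants of the $x_C$ are rational, since those of the $z_i$ are.

\begin{proposition}\label{prop:flip}
Let $\Ss$ be a maximal collection, let $N\in\Ss$ be non-frozen, and put $\CC=\Ss\setminus\{N\}$. There is exactly one $N'\ne N$ such that $\CC\cup\{N'\}$ is a maximal collection. Moreover $x_{N'}=x_N^{-1}g$, where $g$ is a Laurent polynomial in the $x_C$, $C\in\CC$.
\end{proposition}

\begin{proof}
Consider the Laurent monomials in $\Ss$ that have multidegree zero and are killed by $\xi_C$ for all $C\in\CC$. By Proposition \ref{prop:pure} they form a group of rank one. Its generator $y$ satisfies $\xi_Ny\ne0$. Since $\{y,y\}=0$, the monomial $y$ does not involve $x_N$.

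Let $\theta$ be the grading by the exponent of $x_N$. As a derivation, $\theta$ is a multiple of $\{\,\cdot\,,\log y\}$. So it is a combination of the $\xi_C$ with $C\in\CC$.

\emph{Uniqueness.} Let $\CC\cup\{N''\}$ be a maximal collection. Then $x_{N''}$ is homogeneous and is an eigenvector of each $\xi_C$, $C\in\CC$. So
\[
x_{N''}=x_N^s\,\mu\,\varphi(y),
\]
where $\mu$ is a Laurent monomial in $\CC$ and $\varphi$ is a Laurent polynomial. The same argument, with $N$ and $N''$ exchanged, gives $x_N=x_{N''}^{s''}\mu''\varphi''(y)$ with the same $y$. Hence $ss''=1$ and $s=\pm1$.

If $s=1$, then $\varphi\varphi''$ is a monomial, and so $\varphi$ is a monomial. Then $N''$ is compatible with $N$, which forces $N''=N$. Two completions with $s=-1$ have exponent $1$ relative to each other. By the same argument they coincide.

\emph{Existence.} Suppose that no element of $R$ has a component with $\theta<0$. Let $I\subset R$ be the set of elements whose component with $\theta=0$ vanishes. It is a homogeneous prime ideal containing $x_N$, and $\{I,R\}\subset I$. The $m-1$ elements $x_C$, $C\in\CC$, stay algebraically independent modulo $I$. So $I=(h)$ for a homogeneous prime $h$.

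For a Pl\"ucker coordinate $P_J$, the element $\{h,P_J\}/h\in R$ has the multidegree of $P_J$. It is therefore a multiple of $P_J$. By Corollary \ref{cor:converse}(c), $h$ is a frozen variable. But the frozen variables belong to $\CC$, so they do not lie in $I$. This is a contradiction.

Hence some Pl\"ucker coordinate has a component with $\theta<0$. Apply Theorem \ref{thm:flow} to it and to $\CC$. Since $\theta$ is a linear function of the weight, some vertex has $\theta<0$. By Theorem \ref{thm:flow}(b), there is a tight $N'$ such that $x_{N'}$ is a joint eigenvector with $\theta<0$. By Corollary \ref{cor:converse}(b), $N'$ is compatible with $\CC$. It does not lie in $\Ss$, so it is the required completion, and it has $s=-1$.
\end{proof}

\begin{proposition}\label{prop:irred}
If $N$ is tight, then $x_N$ is irreducible.
\end{proposition}

\begin{proof}
Let $h$ be an irreducible factor of $x_N$. Enlarge the Grassmannian, and extend $N$ to a maximal collection $\Ss$. By Corollary \ref{cor:converse}(a), $h$ is log-canonical with the determinant of every tight configuration compatible with $N$. So $h$ is a Laurent monomial in $\Ss$, by Proposition \ref{prop:pure}.

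Let $C\in\Ss$ be non-frozen and different from $N$, and let $C'$ be its flip. Both $h$ and the $x_D$, for $D\in\Ss\setminus\{C\}$, are log-canonical with $x_{C'}$. But $x_C$ is not. So $x_C$ does not occur in $h$.

Thus $h$ is a power of $x_N$ times a Laurent monomial in the frozen variables. Each frozen variable is a prime involving a new index, so it divides neither $h$ nor $x_N$. Hence $h$ is a power of $x_N$, and $h=x_N$.
\end{proof}

\section{Every cluster variable has a tight necklace}

We can now compare flips with mutations and prove the two main theorems.

\begin{proposition}\label{prop:cluster}
Every cluster has the form $\{x_C:C\in\Ss\}$ for a maximal collection $\Ss$. Mutating the cluster at $x_N$ corresponds to flipping $\Ss$ at $N$.
\end{proposition}

\begin{proof}
A Pl\"ucker cluster has this form, by (C2), Corollary \ref{cor:converse}(b) and Lemma \ref{lem:indep}(a). Suppose that a cluster corresponds to $\Ss$. Let $x=x_N$ be mutable, with exchange relation $xx'=A+B$, and let $N'$ be the flip of $N$. By Proposition \ref{prop:flip},
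\[
x_{N'}=x^{-1}g=x'\cdot\frac{g}{A+B},
\]
where $g$ is a Laurent polynomial in the other variables of the cluster.

By (C1), $x_{N'}$ is a Laurent polynomial in the mutated cluster. So $g/(A+B)$ is also a Laurent polynomial in the other variables. The prime $x'$ divides none of these variables, so it divides $x_{N'}$ in $R$. By Proposition \ref{prop:irred}, $x_{N'}=x'$. The claim follows by induction on the number of mutations.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
By Proposition \ref{prop:cluster}, every cluster or frozen variable $x$ equals $x_N$ for some tight $N$, whose rank is the degree of $x$. This $N$ is unique. Indeed, two tight configurations with the same determinant are compatible by Corollary \ref{cor:converse}(b), so they coincide by Lemma \ref{lem:indep}(a). Let $w(x)$ be the necklace of $N$.

By Lemma \ref{lem:tight}, the necklace determines $N$, and hence $x$. For distinct variables $x=x_N$ and $x'=x_{N'}$, the same lemma gives
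\[
\cro(w(x),w(x'))-rr'=\delta(N,N')\ge0 .
\]
By Corollary \ref{cor:converse}(b), equality holds exactly when $x$ and $x'$ are log-canonical.

Variables in a common cluster are log-canonical by (C2). Conversely, let $x$ and $x'$ be log-canonical. We may assume that both are mutable. Take a seed in which $x'=x_j$, and expand $x$ as in (C3). By (C2), $x$ is an eigenvector of $\xi_{x_j}$ only if its polynomial does not involve $y_j$. So $x$ and $x'$ lie in a common cluster by (C3). This proves Theorem A.

Lemma \ref{lem:tight} identifies collections with weakly separated collections of tight necklaces. Theorem B is then the combination of Propositions \ref{prop:pure}, \ref{prop:flip} and \ref{prop:cluster}.
\end{proof}

\end{document}
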